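\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\RH}{RH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\diag}{diag}
\def\ZZ{\mathbb Z}
\def\QQ{\mathbb Q}
\def\FF{\mathbb F}
\def\cb{\mathcal B}
\def\cc{\mathcal C}
\def\ce{\mathcal E}
\def\cf{\mathcal F}
\def\ci{\mathcal I}
\def\ck{\mathcal K}
\def\co{\mathcal O}
\def\ct{\mathcal T}
\def\cu{\mathcal U}
\def\cv{\mathcal V}
\def\fS{\mathfrak S}
\def\fR{\mathfrak R}
\def\fM{\mathfrak M}
\def\fm{\mathfrak m}
\def\bP{\mathbf P}
\def\perf{\mathrm{perf}}
\def\<{\langle}
\def\>{\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

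\begin{document}
\title[Siegel modular varieties at infinite level]{Cohen-Macaulayness of Siegel modular varieties at infinite level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Shimura variety, level structure, perfectoid ring, perverse sheaf}
\subjclass[2020]{14G35, 14G45, 13H10}

\begin{abstract}
For $p>\max(g,3)$, we show that the Siegel modular variety of genus $g$ and level $\Gamma(p^\infty)$ has a natural perfectoid integral model, and that this model is Cohen-Macaulay: it is faithfully flat over the smooth model of hyperspecial level.
\end{abstract}

\maketitle

\section*{Introduction}

When the level at $p$ is parahoric, the singularities of a Shimura variety are those of its local model, and they are Cohen-Macaulay. He \cite{He} proved this for parahoric subgroups of a hyperspecial group. For the general case, see Haines and Richarz \cite{HR} and He, Schremmer and Yu \cite{HSY}. Much less is known below parahoric level. For level $\Gamma_1(p)$ we refer to Pappas and Rapoport \cite{PR}.

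The guiding example is the modular curve. By Drinfeld \cite{D} and Katz and Mazur \cite{KM}, its normal model of level $\Gamma(p^n)$ is finite and flat over the model without level at $p$. The limit of these models is perfectoid \cite{Lu}, \cite{RC}. Drinfeld's level structures rely on the formal group having dimension one. In higher dimension, Chai and Norman \cite{CN} showed that the generalization proposed in \cite{KM} is not flat. Flat replacements have been found for some particular group schemes \cite{W}, \cite{Gu}.

In this paper we show that flatness holds in higher genus at the top of the tower. Scholze \cite{Sch} proved that the Siegel variety $S_\infty$ of level $\Gamma(p^\infty)$ is a perfectoid space. Pilloni and Stroh \cite{PS} obtained formal models of it by blowing up. We use no blow-up. For an affine open $\Spf R$ of the smooth Siegel moduli scheme, we simply take the ring $R_\infty$ of integral functions on its inverse image in $S_\infty$. We prove that $R_\infty$ is perfectoid and faithfully flat over $R$ (Theorem \ref{main}).

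Thus $R_\infty$ is a big Cohen-Macaulay algebra for all the normal models of finite level. Bhatt \cite{Bh} obtains such algebras by passing to all finite covers. Here one $p$-adic Lie tower, \'etale on the generic fiber, is enough.

We now outline the proof. He \cite{He} studies the local model through a boundary divisor of the wonderful compactification, using a map of Springer. We use the corresponding partial compactification of $GSp_{2g}$ as a space of Frobenius matrices. This gives smooth varieties $X_n$ in characteristic $p$, with finite covers $X(n)$ which parametrize level structures. Let $\cf_n$ be the direct image of $\FF_p$ under $X(n)\to X_n$. By the Riemann-Hilbert correspondence, flatness of the perfected tower follows if the $\cf_n$ become perverse in the limit. For this dictionary see \cite{BBL} and \cite{Ca}.

The singularities of $X(n)$ are hard to describe, and we avoid them. In Sections 2 and 3, we attach a perverse sheaf to each irreducible representation of the monodromy group of each $p$-rank stratum. We show that there are no nonzero morphisms between different ones. It follows that the perverse cohomology sheaves of $\cf_n$ are supported on entire $p$-rank strata. Hence perversity can be tested on any family on which these strata have the expected codimension.

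We test it on products of elliptic curves. There it becomes a statement about the homology of a complex of isotropic frames, which is proved in Section 4 and applied in Section 5.

Tilting then gives flatness after adjoining $p$-power roots of local coordinates. In Section 6 we remove these roots. The Kodaira-Spencer isomorphism makes the Galois action look like differentiation of divided powers, and this kills the Galois cohomology. The argument is an integral, characteristic $p$ relative of the geometric Sen theory of Pan \cite{Pan}.

The theorem has two limitations. We do not treat small primes. We also make no claim that the models of finite level are Cohen-Macaulay, or that their functions are dense in $R_\infty$.

\section{The integral model}

\subsection{} Fix $g\ge1$ and a prime $p>\max(g,3)$. Set $k=\bar\FF_p$ and $d=g(g+1)/2$. Let $\Lambda=\ZZ_p^{2g}$ with its standard symplectic form, and let $G=Sp(\Lambda)$. We write $A^*$ for the adjoint of a matrix $A$, and $\sigma$ for Frobenius.

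Let $\fS$ be the $p$-adic completion over $W(k)$ of the moduli scheme of principally polarized abelian varieties $\mathcal A$ of dimension $g$, with a fixed principal level structure of level $\ge3$ prime to $p$. Let $S_\infty$ be the pro-\'etale torsor over the adic generic fiber of $\fS$ which parametrizes symplectic similitudes $H^1(\mathcal A,\ZZ_p)\cong\Lambda$. For an affine open $\Spf R\subset\fS$, let $R_\infty$ be the ring of sections of $\widehat\co^+$ on the inverse image of $\Spf R$ in $S_\infty$.

\begin{thm}\label{main}
The following statements hold for $\Spf R$ in a basis of affine opens of $\fS$.

(1) The inverse image of $\Spf R$ in $S_\infty$ is the affinoid perfectoid space $\Spa(R_\infty[1/p],R_\infty)$. The $\Spf R_\infty$ glue to a formal scheme $\fS_\infty$, affine over $\fS$.

(2) The map $R\to R_\infty$ is faithfully flat.

(3) The reduced special fiber of $\fS_\infty$ is perfect. Its points over a geometric point $x$ are the split injections $H^1_{\text{\rm\'et}}(\mathcal A_x,\ZZ_p)\to\Lambda$ with isotropic image.
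\end{thm}

\subsection{}\label{rh} We recall two tools. Let $Y$ be a noetherian $\FF_p$-scheme. For a coherent sheaf $E$ with a $\sigma$-linear endomorphism $\varphi$, let $\Sol(E)$ be the \'etale sheaf $\ker(\varphi-1)$. If $E$ is locally free, we call it a \emph{$\varphi$-bundle}. On $\varphi$-bundles, $\Sol$ commutes with pullback and tensor product.

By \cite{BP} and \cite[Theorem 1.0.2]{BL}, there is an exact functor $\RH$ from \'etale $\FF_p$-sheaves to quasi-coherent sheaves on $Y_\perf$ with bijective Frobenius. It commutes with pullback, the sequence
\[0\to F\to\RH(F)\xrightarrow{\varphi-1}\RH(F)\to0\]
is exact, and $\RH(\Sol E)=\varinjlim_\varphi E$. In particular, $\RH(\Sol E)$ is flat over $Y_\perf$ for a $\varphi$-bundle $E$. Also, $\RH$ sends the direct image of $\FF_p$ under a finite map $Y'\to Y$ to the structure sheaf of $Y'_\perf$.

On a smooth $k$-variety we use perverse $\FF_p$-sheaves \cite{Ga}, \cite{EK}, normalized so that the constant sheaf in degree $0$ is perverse. They have finite length. Pullback along a locally trivial fibration with smooth connected fiber is exact and fully faithful. Those which are equivariant for a smooth connected group form a full subcategory, stable under subquotients. See \cite[\S\S2--3]{Ca}.

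\section{Frobenius matrices and level structures}

\subsection{} Let $\mathbf X$ be the $\ZZ_p$-scheme of pairs $(A,c)$, where $A$ is a $2g\times2g$ matrix of rank $\ge g$ with $A^*A=AA^*=c$. Where its upper left block $a$ is invertible,
\[A=\begin{pmatrix}1&0\\y&1\end{pmatrix}\begin{pmatrix}a&0\\0&c\,{}^ta^{-1}\end{pmatrix}\begin{pmatrix}1&x\\0&1\end{pmatrix}\]
with $x,y$ symmetric. The $G\times G$-translates of this chart cover $\mathbf X$, so $c$ is a smooth morphism. The fiber $c=0$ is Lusztig's variety $Z_J$ used in \cite{He}, for the Siegel parabolic subgroup.

For an element $\tau$ of a $k$-algebra, set $t=\tau^{p-1}$ and define Witt vectors
\[\pi=[1+\tau]-1,\qquad \xi=\sum_{i=0}^{p-1}[1+\tau]^i.\]
Then $\sigma(\pi)=\xi\pi$, and the initial components of $\pi$ and $\xi$ are $\tau$ and $t$. Let $X_n$ be the $k$-variety of pairs $(A,\tau)$ with $(A,\xi)\in\mathbf X(W_n)$. It is smooth, and $X_n\to X_1$ is locally a product with an affine space. The connected group $G(W_n)$ acts by $A\mapsto vA\sigma(v)^{-1}$.

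On $X_n$ we have the $\varphi$-bundle $M=(\co^{2g},A\sigma)$ and the sheaf $\cv_n$ of fixed vectors of $A\sigma$ on $W_n(\co)^{2g}$. Where $\tau\ne0$, $\cv_n$ is a local system of rank $2g$ over $\ZZ/p^n$, with symplectic form $\pi\<\,,\>$. Where $\tau=0$, its stalks are free of rank $\le g$. We call this rank the $p$-rank.

\subsection{} The matrices $h$ over $W_n$ with
\[hA=\sigma(h),\qquad h^*h=\pi\]
form a finite scheme over $X_n$. Over a geometric point, such an $h$ amounts to a map $\cv_n\to\Lambda/p^n$. This map is a symplectic isomorphism if $\tau\ne0$, and is any map with isotropic image if $\tau=0$. Let $X(n)$ be the reduced subscheme where the map is injective modulo $p$. It is closed, since $\cv_1$ is represented by a separated \'etale scheme on which $v\mapsto hv$ is locally constant.

Let $\cf_n$ be the direct image of $\FF_p$ under $X(n)\to X_n$. For $Y\to X_n$, set $Y(n)=Y\times_{X_n}X(n)$. The following is the characteristic $p$ form of the main theorem.

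\begin{thm}\label{charp}
Let $Y$ be a noetherian affine scheme with a map to $\varprojlim X_n$. Then $\varinjlim\co(Y(n))_\perf$ is faithfully flat over $\co(Y)_\perf$.
\end{thm}

\subsection{}\label{eo} For $0\le s\le g$, let $Z_s\subset X_n$ be the locus where $\tau=0$ and the $p$-rank is $\le s$. Set $Z_{g+1}=X_n$ and $Z_s^\circ=Z_s\setminus Z_{s-1}$. Set $\Gamma_s=GL_s(\FF_p)$ for $s\le g$ and $\Gamma_{g+1}=G(\FF_p)$. Then $\cv_1$ defines a $\Gamma_s$-torsor on $Z_s^\circ$.

The $G$-orbits in $Z_g\subset X_1$ are the Ekedahl-Oort types. By \cite{O} and \cite{MW}, for $s\le g$ the locus $Z_s\subset X_1$ has codimension $g+1-s$ and contains a dense orbit. This orbit consists of the points of $p$-rank $s$ and $a$-number $\le1$.

\subsection{}\label{sheaves} A partition $\lambda$ is \emph{restricted} if $\lambda_i-\lambda_{i+1}\le p-1$ for all $i$. Let $\Xi_{g+1}$ be the set of restricted partitions with at most $g$ parts. For $1\le s\le g$, let $\Xi_s$ consist of those with at most $s$ parts and $\lambda_s\le p-2$. Set $\Xi_0=\{0\}$. Then $\Xi_s$ parametrizes the simple $\FF_p[\Gamma_s]$-modules, and these are absolutely simple.

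Let $L_\lambda$ be the simple strict polynomial functor of highest weight $\lambda$. Let $L^{sp}_\lambda$ be the simple $GSp_{2g}$-module of highest weight $\lambda$ which occurs in the $|\lambda|$-th tensor power of the standard module. Its action extends to $\mathbf X_{\FF_p}$. On $Z_g$, let $N=\im A$, a $\varphi$-bundle of rank $g$. For $\lambda\in\Xi_s$, define
\[P_{g+1,\lambda}=\Sol(L^{sp}_\lambda M),\qquad P_{s,\lambda}=\Sol(L_\lambda N)|_{Z_s}\quad(s\le g),\]
and set $\bP_{s,\lambda}=P_{s,\lambda}[s-g-1]$.

By Smith's theorem \cite[II.2.11]{J}, the top graded piece of a simple module for a parabolic subgroup is a simple module for the Levi subgroup. Hence on $Z_g$ the image of Frobenius on $L^{sp}_\lambda M$ is $L_\lambda N$. It follows that for $r\le\min(s,g)$,
\begin{equation}\label{stalk}
P_{s,\lambda}|_{Z_r^\circ}=L_\lambda(\cv_1).
\end{equation}
This is zero if $\lambda$ has more than $r$ parts.

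\begin{lem}\label{depth}
(1) For any noetherian $Y\to X_n$, the module $\RH(P_{s,\lambda}|_Y)$ has flat dimension $\le g+1-s$.

(2) $\bP_{s,\lambda}$ is perverse on $X_n$.

(3) $\cf_n$ lies in the triangulated category generated by the $\bP_{s,\lambda}$.
\end{lem}

Proof. Let $E_{g+1}=(\co,t\sigma)$ and $E_s=(\wedge^sM)^{\otimes(p-1)}$ for $1\le s\le g$. Then $\Sol(E_s)|_{Z_s}$ is the extension by zero of the constant sheaf on $Z_s^\circ$. So for every $\varphi$-bundle $E$ there is an exact sequence
\[0\to\Sol(E\otimes E_s)|_{Z_s}\to\Sol(E)|_{Z_s}\to\Sol(E)|_{Z_{s-1}}\to0.\]
A $\varphi$-bundle on $Z_g$ extends locally to $X_n$. Thus (1) follows by descending induction on $s$.

By (1) and the Artin-Schreier sequence, the local cohomology of $P_{s,\lambda}$ at a point of codimension $c$ vanishes in degrees $<c-(g+1-s)$. Since $Z_s$ has codimension $g+1-s$, we get (2).

On $Z_s^\circ$, the sheaf $\cf_n$ comes from a representation of $GL_s(\ZZ/p^n)$ or $G(\ZZ/p^n)$. Its composition factors are representations of $\Gamma_s$. By \eqref{stalk} and induction on $s$, their extensions by zero lie in the category in (3). \qed

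\section{Morphisms between the sheaves $\bP_{s,\lambda}$}

\subsection{}\label{slice} We first compute on a version of Steinberg's cross section. Let $\Sigma=\Spec k[\tau,u_1,\dots,u_m]$. Let $M'$ be the $\varphi$-bundle on $\Sigma$ with symplectic basis $e_1,\dots,e_m,f_1,\dots,f_m$ and
\begin{gather*}
\varphi e_i=e_{i+1},\qquad\varphi f_i=t(f_{i+1}+u_{i+1}e_1)\qquad(i<m),\\
\varphi e_m=f_1+\sum u_ie_i,\qquad\varphi f_m=-te_1.
\end{gather*}
It defines a map from $\Sigma$ to the variety $X_1$ of genus $m$. For $b\le m$, the inverse image of $Z_b$ is the affine space $\Sigma_b$ given by $\tau=u_1=\dots=u_{m-b}=0$. Set $\Sigma_{m+1}=\Sigma$. On $\Sigma_b$, the vectors $\varphi e_i$ with $i>m-b$ span a $\varphi$-stable subbundle $N_b\subset N$, and $\varphi$ is nilpotent on $N/N_b$. The origin has $a$-number $\le1$.

We introduce a grading by
\begin{gather*}
\deg e_i=p^{i-1},\qquad\deg f_i=p^m+1-p^{i-1},\\
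\deg u_i=p^m-p^{i-1},\qquad\deg\tau=p^m+1.
\end{gather*}
Then $\varphi$ multiplies degrees by $p$. We write $H^i_0$ for cohomology with support at the origin. If $E$ is a graded $\varphi$-bundle on $\Sigma_b$, then $H^b_0(\Sol E)=H^b_0(E)^{\varphi=1}$. This group lies in degree $0$, and it spans the degree $0$ part of $H^b_0(\RH\Sol E)$.

\begin{lem}\label{vanish}
(1) $H^b_0(\Sigma_b,\Sol L_\lambda N_b)=0$ for $1\le b\le m$ and $\lambda\in\Xi_b$.

(2) $H^{m+1}_0(\Sigma,\Sol L^{sp}_\lambda M')=0$ for restricted $\lambda$ with at most $m$ parts.
\end{lem}

Proof. (1) The matrix of $\varphi$ on $N_b$ involves only the $u_i^p$. By topological invariance, we may take these as the coordinates. They have degrees $d_j=p^{m+1}-p^{m+1-j}$, for $1\le j\le b$. The generators of $L_\lambda N_b$ have degree at most $\sum_j(\lambda_j-\lambda_{j+1})d_j/(p-1)$. This is less than $\sum d_j$, since $\lambda_b\le p-2$. So the coherent local cohomology lies in negative degrees.

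(2) The case $m=0$ is clear. For $m\ge1$, we use the notation of Section 2 in genus $m$. Let $C\subset\mathbb A^{2m}$ be defined by $\<x,\sigma^ix\>=0$ for $0<i<m$. We claim that

(a) The map $\Sigma(1)\to C$, $h\mapsto x=h(e_1)$, is a universal homeomorphism.

We have $\tau=\<x,\sigma^mx\>$. If $\tau\ne0$, the $\varphi^je_1$ with $0\le j<2m$ form a basis, and
\[\varphi^{2m}e_1\equiv\sum u_i^{p^m}\varphi^{m+i-1}e_1\mod(e_1,\dots,e_m).\]
Since $h(\varphi^je_1)=\sigma^jx$, the vector $x$ determines $u$ and $h$. If $\tau=0$, then $h(f_i)=0$. The injectivity condition says that the coordinates of $x$ span the $\FF_p$-space of roots of $T^{p^m}-\sum u_iT^{p^{i-1}}$. Again $x$ determines $u$ and $h$. So the map is injective on geometric points. Being graded, it is finite.

The cover $\Sigma(1)\to\Sigma$ is generically a torsor under $Sp_{2m}(\FF_p)$. Comparing Hilbert series, we see that up to a power of $p$ the degree of the image is
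\[|Sp_{2m}(\FF_p)|\Big/\Big((p^m+1)\prod_i(p^m-p^{i-1})\Big).\]
The prime-to-$p$ part of this number is $\prod_{0<i<m}(p^i+1)$. By B\'ezout's inequality, the image is all of $C$. This proves (a), and shows that $C$ is a complete intersection.

(b) Frobenius fixes no nonzero element of $H^{m+1}_0(\co_C)$.

Let $f$ be the product of the equations of $C$. Then $H^{m+1}_0(\co_C)\subset H^{2m}_0(k[x])$, and the $e$-th power of Frobenius is $\theta\mapsto f^{p^e-1}\theta^{p^e}$. Each monomial of $f^{p^e-1}$ is a product of $2(m-1)(p-1)e$ factors of the form $x_l^{p^j}$. So the base $p$ digits of its exponents add up to at most $2(m-1)(p-1)e$. If $\theta\ne0$ is fixed, some monomial has exponents $p^ea_l-b_l$, with $a_l,b_l\ge1$ bounded independently of $e$. Their digits add up to at least $2m(p-1)e-O(1)$. This is impossible for large $e$, so (b) holds.

Now consider $\mathbb G_m$-equivariant sheaves $F$ on $\Sigma$ whose restriction to each stratum is associated to a representation $F_s$ of $\Gamma_s$. Set
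\[\chi(F)=\sum_i(-1)^i\dim H^i_0(\RH F)_0,\qquad\chi'(F)=\sum_{s=0}^{m+1}(-1)^s[F_s:\mathrm{St}_s].\]
Here $\mathrm{St}_s$ is the Steinberg module of $\Gamma_s$, which is simple and projective. The classes of the $P_{s,\lambda}$ form a basis of the sum of the Grothendieck groups of the $\Gamma_s$. Both $\chi$ and $\chi'$ are additive functions on this group.

They both take the value $1$ on $P_{0,0}$. By (1), $\chi(P_{s,\lambda})=0$ for $1\le s\le m$. For restricted $\lambda$, the module $L_\lambda(\FF_p^r)$ is Steinberg exactly when $\lambda=(p-1)(j,j-1,\dots,1)$ and $r\in\{j,j+1\}$. The module $L^{sp}_\lambda$ is Steinberg exactly when $\lambda$ has this form with $j=m$. So \eqref{stalk} gives $\chi'(P_{s,\lambda})=0$ for all $s\ge1$.

By (a) and (b), $\chi(\cf_1)=0$. Let $n_s$ be the number of isotropic subspaces of dimension $s$ in $\FF_p^{2m}$. Then
\[\chi'(\cf_1)=\sum_{s=0}^m(-1)^sn_sp^{s(s-1)/2}+(-1)^{m+1}p^{m^2}=0.\]
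Indeed, by the Solomon-Tits theorem, the terms are the values of the M\"obius function on the poset of isotropic subspaces with a top element added.

Expanding $\cf_1$ in our basis, we get $\sum_\lambda c_\lambda\chi(P_{m+1,\lambda})=0$, where $c_\lambda>0$ is the multiplicity of $L^{sp}_\lambda$ in the regular representation. But $(-1)^{m+1}\chi(P_{m+1,\lambda})$ is the dimension of the group in (2). So all these groups vanish. \qed

\subsection{} We now return to $X_n$.

\begin{prop}\label{hom}
$\Hom(\bP_{r,\mu},\bP_{s,\lambda})$ is $\FF_p$ if $(r,\mu)=(s,\lambda)$, and is zero otherwise.
\end{prop}

Proof. By \S\ref{rh}, we may take $n=1$, and every morphism is $G$-equivariant. If $r>s$, the group is a negative Ext group between sheaves, so it is zero.

Since $\bP_{r,\mu}$ is a single sheaf placed in degree $\operatorname{codim}Z_r$, it has no nonzero perverse quotient with smaller support. So a nonzero morphism is nonzero at the generic point of $Z_r$. If $r=s$, it induces a nonzero map on the stalks at a general point of $Z_r$. The stabilizer of this point contains $\Gamma_r$, and we conclude by Schur's lemma.

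Suppose that $r<s$ and that there is a nonzero morphism. Set $m=g-r$ and $b=s-r$. Map $\Sigma$ to $X_1$ by
\[A=\diag(1_r,A',t1_r),\]
where $A'$ is the matrix of $M'$. The origin is the only point which maps into $Z_r$, and it maps into the dense orbit. By \S\ref{eo}, the fiber of the action map $G\times\Sigma\to X_1$ through $(1,0)$ has the expected dimension. So this map is flat at $(1,0)$.

Our morphism gives a nonzero germ of $\mathcal H^b_{Z_r}(P_{s,\lambda})$ at the image of the origin. By Lemma \ref{depth}(1), this sheaf injects into $\mathcal H^b_{Z_r}(\RH P_{s,\lambda})$. So the germ stays nonzero on $G\times\Sigma$. By equivariance, it comes from a nonzero class
\[\theta\in H^b_0(\Sigma_b,E)^{\varphi=1}.\]
Here $E=L^{sp}_\lambda M$ if $s=g+1$, and $E=L_\lambda(\co^r\oplus N_b)$ if $s\le g$.

Let $U\subset G$ be the unipotent radical of the stabilizer of the first block. The truncated exponential gives coordinates $x\in\Hom(M',\co^r)$ and $z\in\Sym^2\co^r$ on $U$, to which we assign weights $1$ and $2$. The subscheme $\cu\subset U\times\Sigma_b$ defined by
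\[\sigma(x)=xA',\qquad\sigma(z)=tz\]
stabilizes $A$. Its ring of functions is free over $\Sigma_b$, with basis the monomials whose exponents are $<p$. Its fiber over the origin has only one point. By equivariance, $v\theta=\theta$ in $H^b_0(E)\otimes\co(\cu)$, where $v$ is the universal point of $\cu$.

The center of the Levi subgroup gives a $\varphi$-stable grading $E=\bigoplus_{j\ge0}E_j$, in which $U$ lowers $j$. Let $\theta_j$ be the nonzero component of $\theta$ with $j$ maximal. The equations of $\cu$ replace $p$-th powers by terms of smaller weight. Take the terms of weight $i>0$ in the $E_{j-i}$-component of $v\theta=\theta$. They show that $\theta_j$ is invariant under the Frobenius kernel of $U$.

If $s\le g$, this kernel acts through its surjection onto the Frobenius kernel of $\Hom(N_b,\co^r)$. In both cases $\lambda$ is restricted. By Curtis's theorem \cite[II.3.15]{J}, the invariants of the Frobenius kernel in the simple module form the top graded piece. Thus $j=0$.

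By Smith's theorem, $E_0$ is a sum of copies of $L^{sp}_{\lambda'}M'$ or of $L_{\lambda'}N_b$, where $\lambda'=(\lambda_{r+1},\lambda_{r+2},\dots)$. This contradicts Lemma \ref{vanish}. \qed

\subsection{} Let $\cc_n$ be the category of perverse sheaves on $X_n$ which are successive extensions of the $\bP_{s,\lambda}$. By Proposition \ref{hom} and Ringel's simplification lemma \cite[1.2]{Ri}, $\cc_n$ is closed under kernels and cokernels, and its simple objects are the $\bP_{s,\lambda}$. So the complexes with perverse cohomology in $\cc_n$ form a triangulated category. Lemma \ref{depth}(3) now gives

\begin{cor}\label{wide}
${}^pH^j(\cf_n)\in\cc_n$ for all $j$.
\end{cor}

\section{Isotropic frames}

\subsection{} In this section homology has coefficients in $\FF_p$. Let $Q$ be a finite free $\ZZ_p$-module with an alternating form. Suppose that the radical $U$ is a summand and that $Q/U$ is unimodular of rank $2m\le2g$.

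Let $\ci_n(Q,U)$ be the simplicial complex whose simplices are the sets of pairwise orthogonal vectors in $Q/p^n$ which are linearly independent modulo $U+pQ$. Call $v,w$ \emph{opposite} if $\<v,w\>$ is a unit. Given $m$ mutually orthogonal pairs $v_i,w_i$ of opposite vectors, the join
\[\partial[v_1,w_1]*\dots*\partial[v_m,w_m]\]
is an $(m-1)$-cycle. We call it an \emph{octahedron}. Similar cycles appear in the theory of symplectic modular symbols \cite{Gun}.

We first work modulo a fixed $p^n$. For an isotropic summand $L\supset U$, let $\cb(L,U)$ be the subcomplex on the vectors of $L$. It is the independence complex of a matroid, so its reduced homology is concentrated in the top degree. Let $Z(L,U)$ be its group of top cycles.

\begin{lem}\label{lagr}
If $L/U$ is Lagrangian, then $Z(L,U)$ is contained in the span $O$ of the octahedra.
\end{lem}

Proof. We use induction on $m$. For $m=1$, it suffices to note that any two vertices have a common opposite. Let $m\ge2$.

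(a) If $U\subsetneq U'\subsetneq L$ is a summand, then $Z(U',U)*Z(L,U')\subset O$.

By induction, a cycle in $Z(L,U')$ is a sum of octahedra $o$ for $(U'^\perp,U')$. For each $o$, a cycle in $Z(U',U)$ is a sum of octahedra for $(o^\perp,U)$. This proves (a).

(b) If any $m$ of $v_0,\dots,v_m\in L$ form a basis of $L/U$, then $\partial[v_0,\dots,v_m]\in O$.

Write $v_0\equiv\sum a_iv_i$ modulo $U$, and set $v=a_1v_1+a_2v_2$. Up to sign, our cycle is
\[\partial[v,v_1,v_2]*\partial[v_0,v_3,\dots,v_m]+\partial[v_1,v_2]*\partial[v,v_0,v_3,\dots,v_m].\]
Statement (a) applies to the second term, and also to the first if $m\ge3$. It remains to treat a triangle $a,b,c$ in a Lagrangian of a unimodular module of rank $4$.

For opposite $x,x'$, choose a primitive $u$ orthogonal to both. Let $\{x,x'\}$ be the class of $[x,u]+[u,x']$ modulo $O$. Opposite choices of $u$ differ by an octahedron, so the class is independent of $u$. Three pairwise opposite vectors have a common primitive orthogonal vector, and hence $\{x,x'\}+\{x',x''\}=\{x,x''\}$.

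Choose $y$ opposite to $a,b,c$. Then choose $x\perp b$ opposite to $a$ and $y$. It is also opposite to $c$, and
\[[a,b]+[b,c]\equiv\{a,x\}+\{x,c\}=\{a,y\}-\{c,y\}.\]
Summing over cyclic permutations, we see that twice the triangle lies in $O$. This proves (b).

Next, in a finite matroid of positive rank, the top cycles are spanned by joins $\partial C*\zeta$, where $C$ is a circuit of size $\ge2$ and $\zeta$ is a top cycle of the contraction by $C$. This is clear in rank one, and in the presence of a coloop. Otherwise choose a non-loop $e$, and use induction and the exact sequence
\[0\to Z(\mathcal M\setminus e)\to Z(\mathcal M)\to Z(\mathcal M/e)\to0.\]
A generator $\partial C*\zeta$ on the right lifts to $\partial(C\cup e)*\zeta$ if $C\cup e$ is a circuit. If not, $C$ is a circuit of $\mathcal M$, and we lift $\zeta$ to $\mathcal M/C$.

We apply this repeatedly. Suppose that we have split off pairs $\partial[w_i,w_i']$ for $i<j$, and that the remaining factor lies in $Z(L,U+\<w_1,\dots,w_{j-1}\>)$.

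If the next circuit $C$ has size $\ge3$, replace one of its vertices by a parallel element of the matroid which is exactly a linear combination of the other vertices. The resulting cycle falls under (a) or (b), with $U'=U+\<C\>$. The difference has one more pair as a factor.

If the next circuit is a pair $\{w,w'\}$, we write its boundary as a telescoping sum. This reduces us to the cases $w'\equiv cw$ and $w'\equiv w+cw_i$ modulo $U+pL$, with $c$ a unit and $i<j$.

We are left with joins $z$ of $m$ such pairs. After rescaling the basis $\bar w_j$ of $L/(U+pL)$, each pair reduces, up to scalars, to $\{\bar w_j,\bar w_j\}$ or to $\{\bar w_j,\bar w_j-\bar w_i\}$ with $i<j$. Let $a\in L$ lift $\sum\bar w_j$. In the basis given by any facet of $z$, each $\bar w_j$ is a sum of distinct basis vectors, including the $j$-th one. So the coordinates of $\bar a$ are integers between $1$ and $m$. They are nonzero because $p>m$. Hence $z=\partial(a*z)$ is a sum of cycles as in (b). \qed

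\subsection{} We now let $n$ vary.

\begin{prop}\label{frames}
Given $n$, for all large $n'$ the image of $\tilde H_i(\ci_{n'}(Q,U))$ in $\tilde H_i(\ci_n(Q,U))$ is zero if $i\ne m-1$, and is spanned by octahedra if $i=m-1$.
\end{prop}

Proof. Let $\ct_n$ be the poset of isotropic summands $U'\supsetneq U$ modulo $p^n$. The limit of the $\ct_n$ is the topologized Tits building of $Sp_{2m}(\QQ_p)$. By Borel and Serre \cite{BoS}, $\varinjlim\tilde H^i(\ct_n)$ vanishes for $i\ne m-1$, and is the smooth Steinberg representation for $i=m-1$. By Grosse-Kl\"onne \cite[Theorem A]{GK}, a nonzero element of this representation has a nonzero alternating sum over some Iwahori translate of the standard apartment. So the analogue of the proposition holds for $\ct_n$, with the apartments of symplectic bases in place of octahedra. It holds for the posets $\ct_{n,>U'}$ for the same reason.

Taking spans maps the poset of simplices of $\ci_n$ to $\ct_n$, with fibers $\cb(U',U)$. As in \cite[\S9]{Q}, filtering by the rank of $U'$ gives a spectral sequence which converges to $\tilde H_*(\ci_n)$ and is functorial in $n$. Its first page is
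\[\bigoplus_{U'\supset U}Z(U',U)\otimes\tilde H_*(\ct_{n,>U'}),\]
with degrees as for joins. Up to pro-isomorphism, this is concentrated in total degree $m-1$, and is spanned by tensors of cycles $\theta\in Z(U',U)$ with apartments. Such a tensor is the leading term of $\theta*o$, where $o$ is an octahedron for $(U'^\perp,U')$. By Lemma \ref{lagr} for $(o^\perp,U)$, the cycle $\theta*o$ is a sum of octahedra. \qed

\section{Flatness in characteristic $p$}

\subsection{} We regard sheaves on $X_n$ as sheaves on $X_{n'}$ for $n'\ge n$.

\begin{prop}\label{perv}
For $j\ne0$, the map ${}^pH^j(\cf_n)\to{}^pH^j(\cf_{n'})$ is zero for $n'$ large.
\end{prop}

Proof. Only $j<0$ can occur. By Corollary \ref{wide}, the images lie in $\cc_{n'}$, and their lengths are non-increasing in $n'$. Suppose that they are never zero. After increasing $n$, we obtain a nonzero $K\subset{}^pH^j(\cf_n)$ in $\cc_n$ which injects at all higher levels. Its support is $Z_r$ for some $r\le g$. Set $m=g-r$.

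Let $Y=\Spec k[[\tau,u_1,\dots,u_m]]$. Map it to $\varprojlim X_n$ by the orthogonal sum
\[A=\begin{pmatrix}1&0\\0&\xi\end{pmatrix}^{\oplus r}\oplus\ \bigoplus_{l=1}^m\begin{pmatrix}[u_l]&-\xi\\1&0\end{pmatrix}.\]
This map is equivariant for the symmetric group $\Pi\subset G(\ZZ_p)$ which permutes the last $m$ blocks. The inverse image of $Z_s$ has codimension $g+1-s$ for $s\ge r$, and is empty for $s<r$.

By Lemma \ref{depth}(1), for $F\in\cc_n$ the group $H^i_0(Y,\RH F)$ vanishes unless $i=m+1$. So $\Phi(F)=H^{m+1}_0(Y,\RH F)$ is exact on $\cc_n$, and
\[\Phi({}^pH^j\cf_n)=H^{m+1+j}_0(B_n),\qquad B_n=\co(Y(n))_\perf.\]
The space $\Phi(K)$ is a nonzero successive extension of spaces $L_\lambda(\FF_p^r)\otimes k$. Frobenius is bijective on it. The group $\Pi$ acts trivially on the graded pieces, and hence on $\Phi(K)$, since $p>m$. We obtain a class $\theta\in H^i_0(B_n)$ with $i\le m$, fixed by Frobenius and by $\Pi$, which is nonzero at all higher levels.

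Let $\bar B_n=(B_n/\tau)_\perf$. The kernel of $B_n\to\bar B_n$ is a successive extension of the modules $\RH\Sol(L^{sp}_\lambda M\otimes E_{g+1})$, so it is flat. Therefore $\theta$ remains nonzero in all the groups $H^i_0(\bar B_{n'})$.

Fix a large $n'$. Make the same finite extension $k[[u_l]]\subset k[[u_l']]$ in each variable, so that on $\tau=0$, $u_l\ne0$ the rank one local system $\cv_{n'}$ of the $l$-th block becomes trivial. This base change is faithfully flat. The fiber $\tau=0$ of $Y(n)$ is now a disjoint union, indexed by the isotropic split injections $(\ZZ/p^n)^r\to\Lambda/p^n$. Consider the piece indexed by an injection with image $U$.

A point of this piece assigns a vector to each $l$ with $u'_l\ne0$, and these vectors form a simplex of $\ci_n(U^\perp,U)$. Let $\ck_n$ be the complex of such simplices with their vertices labelled by distinct elements of $\{1,\dots,m\}$. Comparing the direct images of $\FF_p$, we see that our piece and the completed Stanley-Reisner scheme of $\ck_n$ have the same perfection.

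By Hochster's formula \cite[5.3.8]{BH}, the Frobenius-fixed part of its $H^i_0$ is $\tilde H^{i-1}(\ck_n)$. The isomorphism is induced by the map to the poset of faces, so it is compatible with change of level and with restriction. The $\Pi$-invariant cochains of $\ck_n$ are the cochains of $\ci_n(U^\perp,U)$. Proposition \ref{frames} now shows that $i=m$ and that $\theta$ is nonzero on some octahedron.

We show that this is impossible. Let $Y_1'$ be the normalization of $k[[\tau,u']]$ in a finite field extension, normal over $k[[\tau,u]]$, over which one block has a level $n$ structure. Statement (a) in the proof of Lemma \ref{vanish}, for $m=1$, shows that the monodromy of this block modulo $p$ is $SL_2(\FF_p)$. So $Y_1'$ has two branches $C^\pm$ of $\tau=0$ along which the level structure gives opposite vectors. Let $c$ be their pairing.

Suppose first that the octahedron has $\<v_l,w_l\>=c$ for all $l$. Let $Y'$ be the completed product of $m$ copies of $Y_1'$ over $k[[\tau]]$. It is finite and flat over $Y$. Map the $l$-th block to the span of $v_l,w_l$, so that $C^+$ and $C^-$ give $v_l$ and $w_l$. Map the first $r$ blocks to the orthogonal complement, extending the given injection. This defines a map $Y'\to Y(n)$ over $Y$. The restriction of $\theta$ to $\prod(C^+\cup C^-)$ is its value on the octahedron. It vanishes, because $H^m_0(\co(Y')_\perf)=0$.

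Any octahedron is a sum of octahedra of this kind. Indeed, $\partial[v,w]=\partial[v,x]-\partial[w,x]$, where $x$ is the vector in the span of $v,w$ with $\<v,x\>=\<w,x\>=c$. This is the desired contradiction. \qed

\subsection{} We can now prove Theorem \ref{charp}. By Proposition \ref{perv},
\[\varinjlim\co(Y(n))_\perf=\varinjlim\RH({}^pH^0(\cf_n)|_Y).\]
By Corollary \ref{wide} and Lemma \ref{depth}(1), each complex on the right has Tor-amplitude in cohomological degrees $\ge0$. The left side is a module, so it is flat. It is faithfully flat because the finite maps $Y(n)\to Y$ are surjective. \qed

\section{Proof of the main theorem}

\subsection{} Let $\Spf R$ be a small connected neighborhood of a closed point $x\in\fS$, with \'etale coordinates $T_1,\dots,T_d\in R^\times$. Set $\partial_i=T_i\,\partial/\partial T_i$. Let $\fR=R[[q-1]]$, with $\sigma(q)=q^p$ and $\sigma(T_i)=T_i^p$. Set $R^\flat=\fR/p$, and let $\tau\in R^\flat$ be the image of $q-1$. The canonical map $\fR\to W(R^\flat)$ sends $q$ to $[1+\tau]$. So we write $\pi=q-1$ and $\xi=(q^p-1)/(q-1)$.

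Then $(\fR,\xi)$ is a prism over $R$. It carries an action of $\Delta=\ZZ_p^d$, whose generator $\gamma_i$ multiplies $T_i$ by $q^p$ and fixes $q$ and the other $T_j$. Its perfection corresponds to the perfectoid ring $R'=R[\zeta_{p^\infty},T^{1/p^\infty}]^\wedge$, whose tilt is the $\tau$-adic completion of $R^\flat_\perf$.

Let $\fM$ be the prismatic $H^1$ of $\mathcal A$ over $\fR$. We use the following facts from \cite[Theorem 1.8]{BS} and \cite[\S\S4.5--4.6]{ALB}.

The module $\fM$ is projective of rank $2g$, and its formation commutes with base change of prisms. In particular, $\Delta$ acts on it, and acts trivially modulo $\pi$. The polarization gives a perfect alternating pairing with values in $(\fR,\xi\sigma)$. After shrinking $\Spf R$ we choose a symplectic basis. The Frobenius matrix $A$ then satisfies $(A,\xi)\in\mathbf X(\fR)$. The \'etale realization of $\fM$ is $H^1(\mathcal A,\ZZ_p)$. Over a crystalline prism, $\sigma^*\fM$ gives crystalline cohomology, and modulo $(p,\pi)$ the kernel of $A$ is the Hodge filtration.

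We thus have a map from $Y=\Spec R^\flat$ to $\varprojlim X_n$. Set
\[B=\varinjlim\co(Y(n))_\perf.\]
By Theorem \ref{charp}, $B$ is faithfully flat over $R^\flat_\perf$. Let $\hat B$ be its $\tau$-adic completion, and let $B^\sharp=W(\hat B)/\xi$ be the untilt. Let $h$ be the universal level structure over $W(B)$. If $G_\gamma$ is the matrix of $\gamma\in\Delta$ on $\fM$, then
\begin{equation}\label{gamma}
G_\gamma\gamma(A)=A\sigma(G_\gamma),\qquad\gamma(h)=hG_\gamma.
\end{equation}

\subsection{}\label{ks} Write $G_{\gamma_i}=1+\pi\Theta_i$. Over the divided power envelope of $\pi$, the crystalline comparison shows that $\gamma_i$ acts on $\sigma^*\fM$ by the Taylor series of the Gauss-Manin connection. So this connection on $\sigma^*\fM/\pi$ is $\partial_i+\sigma(\Theta_i)$. Expanding \eqref{gamma} to first order in $\pi$ gives
\[\Theta_i\equiv A\circ(\partial_i+\sigma(\Theta_i))\circ A^*\mod(p,\pi).\]
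Since $\im A^*=\ker A$ modulo $(p,\pi)$, this is the Kodaira-Spencer class of $\partial_i$. Hence the $\Theta_i(x)$ form a basis of $\mathfrak n=\Sym^2(\im A(x))$. Every basis occurs for some choice of coordinates.

Set $\kappa_i=(\partial_iA)A^*$. Then $\kappa_i(x)=(\psi-1)\Theta_i(x)$, where $\psi(\Theta)=A\sigma(\Theta)A^*$ is a $\sigma$-linear endomorphism of $\mathfrak n$ which depends only on $x$. As $\psi-1$ is surjective, it takes a general basis to a basis. We choose the coordinates accordingly. After shrinking, both the $\Theta_i$ and the $\kappa_i$ are linearly independent at every point of $Y$.

\begin{lem}\label{normal}
$B$ is the integral closure of $R^\flat$ in $B[1/\tau]$.
\end{lem}

Proof. Since $B$ is flat over the regular ring $R^\flat$, it suffices to check this in codimension one. So we pass to the strict henselization at the generic point of $\tau=0$, which is ordinary. In a suitable symplectic basis, $A\equiv\left(\begin{smallmatrix}1&b\\0&t\end{smallmatrix}\right)$ modulo $p$, with $b$ symmetric. A change of basis conjugates the $\kappa_i$ modulo $t$. So the $d$ entries of $b$ have independent differentials in the residue field.

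The level $n$ structures which specialize to a given point form a torsor under $\Sym^2((\ZZ/p^n)^g)$, on which inertia acts by translations. For $n=1$, this torsor is given by $\sigma(y)=ty+b$ with $y$ symmetric. It is connected, since its residue extension has degree $p^d$. By Nakayama's lemma, inertia is transitive for all $n$. So the normalization of $Y(n)$ is a universal homeomorphism over this point, and becomes an isomorphism after perfection. \qed

Let $U_\infty$ be the inverse image of $\Spf R$ in $S_\infty$. The similitude factor makes it a $G(\ZZ_p)$-torsor over the cyclotomic base change of the generic fiber. Let $U_\infty'\to U_\infty$ be the $\Delta$-torsor of $p$-power roots of the $T_i$. By the \'etale comparison, the tilting equivalence and Lemma \ref{normal},
\begin{equation}\label{inv}
U_\infty'=\Spa(B^\sharp[1/p],B^\sharp),\qquad R_\infty=(B^\sharp)^\Delta.
\end{equation}

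\subsection{} Here \emph{almost} refers to the ideal generated by the $p$-power roots of $\tau$, or to its untilt. We compute the continuous cohomology of $\Delta$ by Koszul complexes.

\begin{prop}\label{acyclic}
$H^i(\Delta,\hat B)$ is almost zero for $i>0$.
\end{prop}

Proof. We first treat the subgroup $\Delta'$ generated by the $\gamma_i^p$. For an ideal $I$, let $W(I)$ be the ideal of Witt vectors with components in $I$. Then $\pi\in W(\tau R^\flat)$ and $W(I)W(I')\subset W(II')$.

Fix $\gamma=\gamma_i^p$ and set $e=p^2-p+1$. Since $\gamma_i\equiv1$ modulo $\pi$, the binomial formula gives $G_\gamma\equiv1+p\pi\Theta_i$ modulo $(p\pi^2,\pi^p)$. So modulo $(p,\tau^{p^2})$ we have $\sigma(G_\gamma)\equiv1$ and $\gamma(A)\equiv A$. Multiplying \eqref{gamma} by $A^*$ gives $G_\gamma\equiv1$ modulo $(p,\tau^e)$. Therefore
\[G_\gamma=1+p\pi\Theta_i'+\pi^eE,\qquad\Theta_i'\equiv\Theta_i\bmod\pi,\]
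for some matrix $E$ over $\fR$.

Let $h_0,h_1,\dots$ be the Witt components of $h$. Write $h=[h_0]+VH$, entry by entry. By \eqref{gamma},
\begin{equation}\label{H}
\gamma H-H\equiv\sigma(\pi h\Theta_i')+H\sigma(\pi^eE)\mod W(\tau^eR^\flat[h_0]).
\end{equation}

Give the entries of $h_0$ degree $0$, and those of $h_l$ degree $p^{l-1}$ for $l\ge1$. Let $\ce_0\subset B$ be the $R^\flat$-algebra generated by the entries of $h_0$ and of the $\tau^{(p+5)p^{l-1}}h_l$. Thus a polynomial of degree $\le a$ lies in $\tau^{-(p+5)a}\ce_0$. Set $J=W(\tau^{2p+5}\ce_0)$.

For $l\ge1$, the $l$-th component of a $W(R^\flat)$-linear expression in $h$ has degree $\le p^{l-1}$. This applies to $\sigma(h)=hA$. Hence $[\tau^{p+5}]H$ and $[\tau^{p+5}]\sigma(H)$ have entries in $W(\ce_0)$, and so
\begin{equation}\label{small}
\sigma([\tau^4]H)\equiv0\mod W(\tau\ce_0).
\end{equation}
Writing $\epsilon=[\epsilon_0]+V\epsilon'$ and using \eqref{small} on the second term, we obtain

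(a) If $\epsilon\in W(\tau^{pe}\ce_0)$, then $\epsilon[\tau^4]H\equiv0$ modulo $J$.

For $l\ge1$, the $l$-th component of $[\tau^4]\sigma(\pi h\Theta_i')$ is divisible in $\ce_0$ by $\tau$ to the power
\[4p^l+p-(p+5)p^{l-1}\ \ge\ 4p-5\ \ge\ 2p+5.\]
Here we use $p\ge5$. Also $e\ge2p+5$. So \eqref{H} and (a) give

(b) $[\tau^4](\gamma H-H)\equiv[\tau^{p+4}\sigma(h_0\Theta_i')]$ modulo $J$.

Multiplying (b) by $[\tau^{p+1}]$, we see that $\gamma$ preserves $\ce_0$ and acts trivially on $\ce_0/\tau^{2p+5}$.

By \S\ref{ks} and the identity $h_0^*h_0=\tau$, there are $b_{j\alpha}\in R^\flat[h_0]$ such that
\[\sum_\alpha b_{j\alpha}(h_0\Theta_i')_\alpha=\tau\delta_{ij}.\]
Here $\alpha$ runs over the matrix entries. Define Witt vectors
\[z_j=\sum_\alpha[b_{j\alpha}^p\tau^4]H_\alpha,\qquad1\le j\le d.\]
Since $\gamma(b_{j\alpha}^p)\equiv b_{j\alpha}^p$ modulo $\tau^{pe}$, statements (a) and (b) give
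\begin{equation}\label{z}
\gamma_i^p(z_j)\equiv z_j+\delta_{ij}[\tau^{2p+4}]\mod J.
\end{equation}

Let $\ce$ be generated over $\ce_0$ by the components $z_{j,l}$ of the $z_j$. By \eqref{small}, $z_{j,l}^p\in\tau\ce_0$. The operators $D_i=\tau^{-2p-4}(\gamma_i^p-1)$ preserve $\ce$. They induce derivations of $\ce/\tau$ which kill $\ce_0$. By \eqref{z} and the Witt addition law,
\[D_iz_{j,l}\equiv\delta_{ij}(-1)^l(z_{j,0}\cdots z_{j,l-1})^{p-1}\mod\tau.\]

For $a=\sum a_lp^l$ with $0\le a_l<p$, set $z_j^{[a]}=\prod_lz_{j,l}^{a_l}$. Modulo $\tau$, the operator $D_j$ sends $z_j^{[a]}$ to a nonzero scalar multiple of $z_j^{[a-1]}$. The products $\prod_jz_j^{[a_j]}$ span $\ce/\tau$ over the image of $\ce_0$. Applying the $D_j$ to a relation shows that they form a basis. So the Koszul complex of the $D_j$ on $\ce/\tau$ is exact in positive degrees. The same then holds on $\ce/\tau^a$ for all $a$.

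Now let $c$ be a Koszul cocycle of positive degree for $\Delta'$ in $\hat B$, and write $\mathbf d$ for the differential. Choose $c_0$ over $B$ with $c_0\equiv c$ modulo $\tau^2$. The entries of $c_0$ and $\tau^{-2}\mathbf dc_0$ lie in the perfection of some $R^\flat[h_0,\dots,h_n]$. This ring is finite over $R^\flat$, so some $\tau^a$ multiplies it into $\ce$. For all large $\nu$, the cochain $c_1=\tau^ac_0^{p^\nu}$ has entries in $\ce$, and $\mathbf dc_1\in\tau^{2p^\nu}\ce$. Hence $\tau^{2p+4}c_1$ is a coboundary modulo $\tau^{2p^\nu}$.

Taking $p^\nu$-th roots, we find that $\tau^\varepsilon c$ is a coboundary modulo $\tau^2$ for arbitrarily small $\varepsilon>0$. By successive approximation, $H^i(\Delta',\hat B)$ is almost zero for $i>0$.

It follows that $\hat B^{\Delta'}[1/\tau]$ is the tilt of $(B^\sharp)^{\Delta'}[1/p]$. The latter ring contains the $T_i^{1/p}$, so $\Delta/\Delta'$ acts freely on the geometric points of both. Thus $\hat B^{\Delta'}[1/\tau]$ is Galois over its invariants, and $1$ is a trace. Taking $p$-power roots again, we see that every $\tau^\varepsilon$ is the trace of an element of $\hat B^{\Delta'}$. So the higher cohomology of $\Delta/\Delta'$ on $\hat B^{\Delta'}$ is almost zero. The Hochschild-Serre spectral sequence finishes the proof. \qed

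\subsection{} We now prove Theorem \ref{main}. We have $B^\sharp/p=B/t$, compatibly with $\Delta$. By Proposition \ref{acyclic} and $p$-adic completeness, $H^i(\Delta,B^\sharp)$ is almost zero for $i>0$.

Let $\fm$ be the maximal ideal of $W(k)[\zeta_{p^\infty}]^\wedge$. By \eqref{gamma}, $\Delta$ acts trivially on $B^\sharp/\fm B^\sharp=(B/\tau)_\perf$. Hence \eqref{inv} and the Koszul complex give an exact sequence of $R$-modules
\begin{equation}\label{res}
0\to R_\infty\to B^\sharp\to(\fm B^\sharp)^{d}\to(\fm B^\sharp)^{\binom d2}\to\dots\to\fm B^\sharp\to0.
\end{equation}
All the terms are $p$-torsion free, so it remains exact modulo $p$.

By Theorem \ref{charp}, $B^\sharp/p$ is faithfully flat over $R'/p$, and hence over $R/p$. Since $\fm$ is a union of principal ideals, $\fm B^\sharp/p\fm B^\sharp$ is flat over $R/p$ as well. So $R_\infty/p$ has a finite right resolution by flat modules, and is therefore flat. It is faithfully flat because it maps to $B^\sharp/p$. Finally, $R_\infty$ is $p$-torsion free and $p$-adically complete, and $R$ is noetherian. So $R_\infty$ is flat over $R$ by \cite[Tag 0912]{St}, and faithfully flat since $p$ lies in the Jacobson radical of $R$. This proves (2).

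The untilt of $\hat B^\Delta$ maps to $R_\infty$, and by Proposition \ref{acyclic} this map is an almost isomorphism modulo $p$. So $R_\infty[1/p]$ is perfectoid. Its finite \'etale extensions generated by the roots of the $T_i$ embed in $B^\sharp[1/p]$, as the invariants of open subgroups of $\Delta$, and their union is dense. Thus $U_\infty'$ is a $\Delta$-torsor over $\Spa(R_\infty[1/p],R_\infty)$, and this space equals $U_\infty$. By \eqref{res}, the formation of $R_\infty/p$ commutes with Zariski localization. This proves (1).

By \eqref{res} again, $R_\infty/\fm R_\infty=(B/\tau)_\perf$. Over a geometric point $x$ of the special fiber, $\varprojlim\cv_n=H^1_{\text{\rm\'et}}(\mathcal A_x,\ZZ_p)$. So (3) follows from the definition of $X(n)$. \qed

\end{document}
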